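# Long tours in the plane are hard: a dichotomy for Maximum TSP and Maximum Scatter TSP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that finding a longest tour of a point set in the Euclidean plane is strongly NP-hard, as Fekete conjectured in 1999. We prove the same for finding a tour whose shortest edge is as long as possible, answering a question of Arkin et al. and of Kozma and Mömke. We also solve the second problem in polynomial time under every fixed polyhedral norm. This classifies both problems for all semialgebraic norms in fixed dimension: they are polynomial if the unit ball is a polytope, and strongly NP-hard otherwise.

## 1. Introduction

Given $n$ points in a normed space, **MaxTSP** asks for a tour of maximum total length. **Maximum Scatter TSP (MSTSP)** asks for a tour that maximizes the length of its shortest edge.

### Previous results

MaxTSP has a polynomial-time approximation scheme in fixed dimension, due to Serdyukov and to Barvinok (see [2]). Barvinok, Fekete, Johnson, Tamir, Woeginger and Woodroofe [2] solved it exactly in polynomial time for every fixed polyhedral norm. Fekete [6] proved the Euclidean problem NP-hard in dimension at least three and conjectured that it is NP-hard in the plane [5]. The planar case is Problem 49 of The Open Problems Project.

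Arkin, Chiang, Mitchell, Skiena and Yang [1] introduced MSTSP, solved it for points on a line or a circle, and left its geometric complexity open. The Euclidean problem is NP-hard in dimension at least three [2, 6]. Kozma and Mömke [10] gave an efficient approximation scheme in doubling metrics. They asked whether the planar problem is NP-hard, or equivalently whether Hamiltonian Cycle is NP-complete in complements of unit disk graphs.

To my knowledge, both planar questions have remained open, as has the complexity of MSTSP under polyhedral norms.

### New results

Call a norm on $\mathbb R^d$ **curved** if there are vectors $a,b$ with real algebraic coordinates and a constant $K$ such that

$$\left|\,\|a+tb\|-1-t^2/2\,\right|\le K|t|^3\qquad(|t|\le1).\tag{1}$$

The Euclidean plane is curved, with $a=(1,0)$ and $b=(0,1)$.

**Theorem 1.** *MaxTSP and MSTSP are strongly NP-hard in the Euclidean plane, and under every fixed curved norm. More precisely, for either objective, given an integer $L$ and $n$ distinct points with integer coordinates of absolute value $n^{O(1)}$, it is NP-hard to distinguish $\mathrm{OPT}\ge L+n$ from $\mathrm{OPT}\le L-n$.*

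In particular, Hamiltonian Cycle is NP-complete in complements of unit disk graphs, even when the disks are given. Because of the gap, the hardness of MaxTSP does not come from comparing sums of square roots. With distances rounded to the nearest integer, planar MaxTSP is NP-complete.

**Theorem 2.** *MSTSP is solvable in polynomial time under every fixed polyhedral norm with algebraic coefficients.*

A norm is **semialgebraic** if its unit ball is defined by a Boolean combination of polynomial inequalities with rational coefficients.

**Theorem 3 (dichotomy).** *Fix a semialgebraic norm on $\mathbb R^d$. If its unit ball is a polytope, then MaxTSP and MSTSP are both solvable in polynomial time. Otherwise both are strongly NP-hard.*

For example, in every fixed dimension $d\ge2$, both problems are polynomial for $\ell_1$ and $\ell_\infty$, and hard for $\ell_p$ with rational $1<p<\infty$. The polyhedral case of MaxTSP in Theorem 3 is the result of [2].

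Sections 2–4 prove Theorem 1. Section 5, which is independent of them, proves Theorem 2. Section 6 proves Theorem 3 and gives some consequences.

## 2. Points on a narrow fan

Fekete's reduction [6] places the two colour classes of a grid graph near opposite poles of a sphere. We also use two opposite clusters. A circle supplies only one coordinate, so we encode the second in the distance from the origin.

Fix a curved norm. Implicit constants depend only on this norm and on $a,b,K$. Let $m\ge1$ and $0<\theta\le1/m$. For an integer $x$ with $|x|\le m$ and a radius $r\in[1/2,2]$, put

$$P(x,r)=(-1)^x\,r\,\frac{a+\theta xb}{1+\theta^2x^2/2}.$$

**Lemma 4.** *If $x$ is even and $x'$ is odd, then*

$$\|P(x,r)-P(x',r')\|=r+r'-\frac{\theta^2}{2}\cdot\frac{(x-x')^2}{1/r+1/r'}+O(\theta^3m^3).\tag{2}$$

*If $x,x'$ have the same parity, the distance is at most $|r-r'|+O(\theta m)$.*

*Proof.* The second statement follows from $\|a\|=1$ and $P(x,r)=(-1)^xra+O(\theta m)$.

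For the first, put $\rho=r/(1+\theta^2x^2/2)$, define $\rho'$ likewise, and let $\mu=(\rho x+\rho'x')/(\rho+\rho')$. Then $|\mu|\le m$, and the difference of the two points is $(\rho+\rho')(a+\theta\mu b)$. By (1), its norm is

$$(\rho+\rho')(1+\theta^2\mu^2/2)+O(\theta^3m^3).$$

Substitute the identity

$$(\rho+\rho')\mu^2=\rho x^2+\rho'x'^2-\frac{(x-x')^2}{1/\rho+1/\rho'}.$$

This gives (2) with $1/\rho+1/\rho'$ in the denominator. Replacing that denominator by $1/r+1/r'$ changes the expression by $O(\theta^4m^4)$. ∎

**Rounding.** Each reduction below produces $n$ points $P(x,r)$ with rational $r$ and $\theta$, a rational threshold $\lambda$, and a gap $g\ge n^{-O(1)}$. The optimum is at least $\lambda+g$ on yes-instances and at most $\lambda-g$ on no-instances.

This suffices for Theorem 1. Scale by $R=\lceil Cn^2/g\rceil$, for a large constant $C$, and move each point by $O(n)$ to obtain distinct integer points. This takes polynomial time because $a,b$ are algebraic. The moves change either objective by $O(n^2)$, so $L=\lfloor R\lambda\rfloor$ has the required gap.

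## 3. MaxTSP is hard

A *grid graph* is a finite induced subgraph of the square lattice. Hamiltonian Cycle is NP-complete in grid graphs [8].

Let $G$ be a grid graph with $n\ge3$ vertices. We may assume that $G$ is connected and contains the origin. Give its vertex $(i,j)$ the new coordinates $(x,y)=(i+j,i-j)$. Then $|x|,|y|\le n$ and $x\equiv y\pmod2$. Two vertices are adjacent exactly when $|x-x'|=|y-y'|=1$.

Put $m=n$, $Q=8n$ and $\theta=c_0n^{-6}$, where $c_0>0$ is a small rational constant. Map $v=(x,y)$ to $p_v=P(x,r_v)$, where

$$\frac1{r_v}=1+\frac{2(-1)^xy}{Q}.$$

Thus $r_v\in[4/5,4/3]$. Define a potential

$$\pi(v)=r_v-\frac{\theta^2Q}{4}\cdot\frac{Q/2-(-1)^xy}{Q^2-1}.$$

Let $v=(x,y)$ have even coordinates, let $v'=(x',y')$ have odd coordinates, and put $z=y-y'$. Then $1/r_v+1/r_{v'}=2(Q+z)/Q$, so (2) becomes

$$\|p_v-p_{v'}\|=r_v+r_{v'}-\frac{\theta^2Q}4\cdot\frac{(x-x')^2}{Q+z}+O(\theta^3n^3).$$

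We have the identity

$$\frac{(x-x')^2}{Q+z}=\frac{Q-z}{Q^2-1}+e(v,v'),\qquad e(v,v')=\frac{(x-x')^2-1}{Q+z}+\frac{z^2-1}{(Q^2-1)(Q+z)}.$$

Consequently,

$$\|p_v-p_{v'}\|=\pi(v)+\pi(v')-\frac{\theta^2Q}4\,e(v,v')+O(\theta^3n^3).\tag{3}$$

Both $x-x'$ and $z$ are odd, and $0<Q+z<2Q$. Hence $e(v,v')=0$ if $vv'\in E(G)$, and $e(v,v')\ge4/Q^3$ otherwise.

Put $\gamma=\theta^2/Q^2$. For small $c_0$, the error in (3) is at most $\gamma/(4n)$. Moreover, if $v,v'$ have the same parity, their distance is at most $8/15+O(\theta n)$, whereas $\pi(v)+\pi(v')\ge8/5-O(\theta^2)$. So for all distinct $v,v'$, the quantity

$$\|p_v-p_{v'}\|-\pi(v)-\pi(v')$$

has absolute value at most $\gamma/(4n)$ if $vv'\in E(G)$, and is at most $-\gamma+\gamma/(4n)$ otherwise.

The potentials contribute $\Lambda=2\sum_v\pi(v)$ to every tour. A Hamiltonian cycle of $G$ therefore has length at least $\Lambda-\gamma/4$, and every other tour has length at most $\Lambda-3\gamma/4$. Rounding with $\lambda=\Lambda-\gamma/2$ and $g=\gamma/4$ proves Theorem 1 for MaxTSP. ∎

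## 4. MSTSP is hard

Potentials do not cancel in a bottleneck objective, so we need a different class of graphs.

### 4.1 Cascade graphs

For $(x,y)\in\mathbb Z^2$, call $x$ its *column* and $y$ its *row*. Call the point *even* or *odd* according to the parity of $x$. The **cascade graph** $\Gamma(V)$ of a finite set $V\subset\mathbb Z^2$ is the bipartite graph in which an even $(x,y)$ and an odd $(x',y')$ are adjacent exactly when

$$|x-x'|=1\quad\text{and}\quad y\le y'.$$

**Lemma 5.** *For $V\subset\mathbb Z^2\cap[-m,m]^2$, one can compute fan points $p_v$ and rationals $\lambda$ and $g\ge(2m)^{-O(1)}$ such that edges of $\Gamma(V)$ have length at least $\lambda+g$ and non-edges have length at most $\lambda-g$.*

*Proof.* Put $\theta=c_0m^{-4}$ and $\delta=\theta^2/(2m)$. Map $(x,y)$ to $P(x,1-(-1)^x\delta y)$. All radii are $1+O(\theta^2)$. By (2), the distance between the images of an even $(x,y)$ and an odd $(x',y')$ is

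$$2+\delta(y'-y)-\frac{\theta^2}4(x-x')^2+O(\theta^3m^3).$$

For small $c_0$, the error is at most $\delta/4$. Let $\lambda_0=2-\theta^2/4$. The main term is

- at least $\lambda_0$ if $|x-x'|=1$ and $y\le y'$;
- at most $\lambda_0-\delta$ if $|x-x'|=1$ and $y>y'$;
- at most $\lambda_0-\theta^2\le\lambda_0-\delta$ if $|x-x'|\ge3$.

Points of equal parity are at distance less than $1$. Take $\lambda=\lambda_0-\delta/2$ and $g=\delta/4$. ∎

Theorem 1 for MSTSP follows from Lemma 5 and the next result.

**Proposition 6.** *Deciding whether $\Gamma(V)$ is Hamiltonian is NP-complete, even when all coordinates are $O(|V|)$.*

### 4.2 The construction

We reduce from planar monotone rectilinear 3-SAT, which is NP-complete [4]. Every clause has at most three literals, all positive or all negative. The input includes a crossing-free drawing with the variables $X_1,\dots,X_\nu$ along a line, the positive clauses on one side, and the negative clauses on the other.

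Order the occurrences of the variables along this line. The occurrences of $X_1$ come first, then those of $X_2$, and so on. Planarity gives:

> **(P)** Two clauses of the same sign do not interleave. That is, there are no occurrences $o_1<o_2<o_3<o_4$ with $o_1,o_3$ in one clause and $o_2,o_4$ in the other.

Form a list of **blocks** $B_0,\dots,B_N$. It begins with a *start block*. For each variable $X_i$ in turn, it contains one *finger* for each occurrence of $X_i$, in order, followed by a *switch*. It finishes with an *end block*. Block $B_k$ will lie in rows $2k$ and $2k+1$.

A finger has *side* $s=+1$ if its occurrence is positive, and $s=-1$ otherwise.

**Wires and caps.** The *wire rows* are the two rows of each finger, which have the side of that finger, and rows $1$ and $2N$, which have side $+1$. Pair row $1$ with row $2N$. For a clause with fingers $B_{k_1},\dots,B_{k_t}$, where $k_1<\dots<k_t$, form the pairs

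$$\{2k_1,\,2k_t+1\}\qquad\text{and}\qquad\{2k_j+1,\,2k_{j+1}\}\quad(1\le j<t).$$

By (P), the pairs on each side are noncrossing: if a wire row lies strictly between the rows of a pair on the same side, so does its partner.

For each pair $y<z$ on side $s$, put $M=2(2N+z-y)$. Create two *wires*

$$\{(sx,y):2\le x\le M\},\qquad\{(sx,z):2\le x\le M\},$$

and a *cap* $(s(M+1),z)$. The *near end* of each wire is in column $2s$ and its *far end* is in column $sM$. Wires nested inside this pair are strictly shorter.

**Blocks.**

- A finger $B_k$ on side $s$ consists of its two wires and a *tip* $(s,2k+1)$.
- A switch $B_k$ consists of $(0,2k)$, $(0,2k+1)$, $(1,2k+1)$ and $(-1,2k+1)$.
- The start block consists of wire $1$ and the points $(1,1)$ and $(0,1)$.
- The end block consists of wire $2N$ and the point $(1,2N)$.

Let $V$ be the union of the blocks and the caps. Caps belong to no block. The set $V$ has between $N$ and $O(N^2)$ points, with coordinates $O(N)$.

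Call the following edges of $\Gamma(V)$ **standard**:

- edges between consecutive points of a wire;
- edges from a cap to the far ends of its two wires;
- edges from a tip to the near ends of its two wires;
- the edges of the paths $(2,1),(1,1),(0,1)$ and $(2,2N),(1,2N)$.

The standard edges form one *clause cycle* for each clause, through all its fingers and their caps, and one *return path* from $(1,2N)$ to $(0,1)$. Together these cover all vertices outside the switches.

### 4.3 From an assignment to a Hamiltonian cycle

Given a satisfying assignment, choose the finger of one true literal in each clause. The chosen fingers of $X_i$ all have the same side $s_i$. If there are none, put $s_i=1$.

For a chosen finger $B_k$ of $X_i$, delete from its clause cycle the edge between $(s_i,2k+1)$ and $(2s_i,2k)$. Traverse the resulting path from the first of these points to the second. Traverse the switch $B_k$ of $X_i$ as

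$$(s_i,2k+1),\ (0,2k+1),\ (-s_i,2k+1),\ (0,2k).$$

Starting from $(0,1)$, concatenate these paths in order of $k$, and then go to $(1,2N)$. Each connecting step goes from an even point to an odd point in an adjacent column and a later row, so it is an edge. The return path closes a Hamiltonian cycle.

### 4.4 From a Hamiltonian cycle to an assignment

Let $C$ be a Hamiltonian cycle. Call a vertex *fixed* if both its edges in $C$ are standard.

**Claim.** *For every wire row $y$, the cap of that wire is fixed, and so is every point $(x,y)$ of the wire with $|x|\ge2y+1$.*

*Proof.* We use induction on $y$.

Consider an odd point $(x,y)$ of the wire with $|x|\ge2y+1$. Its neighbours are wire points $(x\pm1,y')$ with $y'\le y$. Those with $y'<y$ are fixed by induction, since $|x\pm1|\ge2y\ge2y'+1$. Their standard edges do not lead to $(x,y)$. Only the two standard neighbours remain, so $(x,y)$ is fixed.

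Next consider the cap. If $y$ is the larger row of its pair, the cap is fixed by induction. Otherwise it is $(s(M+1),z)$ with $z>y$. Its neighbours are wire points in columns $sM$ and $s(M+2)$ and in rows at most $z$. Wires strictly between $y$ and $z$ do not reach these columns. Neighbours in rows less than $y$ are fixed by induction, since $M>4N$, and their standard edges do not lead to this cap. Again only the two standard neighbours remain.

Finally, an even point of the wire with $|x|\ge2y+2$ has two fixed standard neighbours, so it is fixed. ∎

Delete all caps from $C$ to obtain $C'$. By the claim, the far ends of wires have degree $1$ in $C'$ and all other vertices have degree $2$.

Define the *excess* of a vertex set as the sum of the $C'$-degrees of its even points minus that of its odd points. Each wire has excess $1$. Therefore the start block has excess $1$, the end block has excess $-1$, and every other block has excess $0$.

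An edge between two different blocks always has its even end in the earlier block. Summing excesses shows that, for each $k<N$, **exactly one** edge of $C'$ joins $B_0\cup\dots\cup B_k$ to the later blocks. Hence there are indices

$$0=k_0<k_1<\dots<k_q=N$$

such that $C'$ has one edge between $B_{k_{j-1}}$ and $B_{k_j}$ for each $j$, and no other edges between blocks. Call the blocks $B_{k_j}$ *visited*.

Every switch is visited, since otherwise no edge of $C$ leaves it. Every clause has a visited finger, since otherwise no edge of $C$ leaves the vertex set of its clause cycle.

The visited fingers of a variable are consecutive among the visited blocks. Fingers on opposite sides lie in columns $\ge1$ and $\le-1$ respectively, so no edge joins them. Thus all visited fingers of a variable have the same side. Set the variable to true if it has a visited finger on side $+1$, and to false otherwise. Every clause is then satisfied.

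This proves Proposition 6 and completes the proof of Theorem 1. ∎

## 5. MSTSP under polyhedral norms

Write $\|z\|=\max_{i\in[k]}f_i(z)$, where the $f_i$ are linear forms and the list is closed under negation. Throughout this section $k$ is a constant. Comparisons take place in a fixed number field and cost polynomial time.

Let $V$ be the input, with $n\ge3$. The optimum is one of the pairwise distances. So it suffices, given $\ell>0$, to find a Hamiltonian cycle, if one exists, in the graph $G$ joining points at distance at least $\ell$.

We show that any Hamiltonian cycle can be cut into pieces that have short descriptions and can each be rebuilt by matching. Dynamic programming then finds such a decomposition. The cycle patching below is in the spirit of Gilmore and Gomory [7]. Guessing a small connecting structure and completing it by matching follows [2].

### 5.1 The algorithm

An **arc** is a triple $(u,v,i)$ with $f_i(u)+\ell\le f_i(v)$. It has *label* $i$ and *interval* $[f_i(u)+\ell,\,f_i(v)]$, and it represents the edge $uv$ of $G$. Degrees ignore directions.

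Two arcs **touch** if they share an endpoint, or if they have the same label and intersecting intervals. A multiset of arcs is **linked** if it is connected under this relation.

**Lemma 7.** *A linked multiset of arcs in which every vertex has degree $2$ can be turned into a Hamiltonian cycle of $G$ in polynomial time.*

*Proof.* The multiset is a union of disjoint cycles, possibly of length two. If there are several cycles, two arcs $(u,v,i)$ and $(u',v',i)$ on different cycles have intersecting intervals. Then $(u,v',i)$ and $(u',v,i)$ are arcs, and their intervals have the same union as the old two. Exchanging the old pair for the new merges two cycles and keeps the multiset linked. Repeat. ∎

A **demand** is a nonzero function $d:V\to\{0,1,2\}$. Its **terminals** are the vertices of value $1$. Write $d(X)=\sum_{v\in X}d(v)$.

A demand is **simple** if it is the degree function of a multiset of arcs containing a linked submultiset $\Sigma$ of at most $3k$ arcs, such that every arc touches an arc of $\Sigma$. The whole multiset is then linked. Simplicity can be tested in polynomial time: try every $\Sigma$, and solve a perfect $b$-matching problem on the arcs touching it [11, Chapter 31].

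A **decomposition** of $d$ is a rooted tree of demands with root $d$. Each inner node has between $2$ and $14k+2$ children and equals their sum. Each leaf is simple. The *overlap graph* of the decomposition joins two leaves when their supports intersect.

**Proposition 8.** *One can compute in polynomial time a family $\mathcal D$ of demands, each with $O(1)$ terminals, with the following property. If $G$ is Hamiltonian, then the constant demand $2$ has a decomposition whose nodes all lie in $\mathcal D$ and whose overlap graph is connected.*

*Proof of Theorem 2 from Proposition 8.* Given any such decomposition, the multisets at its leaves together satisfy the hypothesis of Lemma 7. So it suffices to search for one.

The *signature* of a decomposition records two things: the partition of the root's terminals induced by the components of the overlap graph, and the number of components containing no such terminal. Each demand in $\mathcal D$ has $O(n)$ possible signatures.

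A vertex in the supports of two children of a node is a terminal of both. Hence the children's signatures determine the parent's signature. We can therefore compute all attainable signatures of all $d\in\mathcal D$ in increasing order of $d(V)$, testing simplicity and trying all tuples of children and signatures. This takes polynomial time. Accept if the constant demand $2$ has a signature with exactly one component. ∎

The rest of this section proves Proposition 8. Fix a Hamiltonian cycle $C$ of $G$.

### 5.2 Pieces and their descriptions

A **host** is a triple $H=(A,B,I)$, where $A,B\subseteq V$ are equal or disjoint and $\emptyset\ne I\subseteq[k]$. Its arcs are the arcs $(u,v,i)$ with $u\in A$, $v\in B$ and $i\in I$. Its *rank* is $|I|$ if $A,B$ are disjoint, and $k+|I|$ otherwise.

We also view $H$ as an undirected graph on $A\cup B$. Let $N(X)$ be the set of vertices with a neighbour in $X$ in this graph. The set $N(X)$ depends only on the minimum of each $f_i$ on $X\cap A$ and its maximum on $X\cap B$. Therefore

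$$\text{every $X$ has a subset $X'$ with $|X'|\le2k$ and $N(X')=N(X)$.}\tag{4}$$

A **piece** is a host $H$ together with a nonempty set $F$ of edges of $C$ that are also edges of $H$. Let $d_F$ be its degree function and $V(F)$ its set of endpoints. Write $F_X$ for the edges of $F$ meeting $X$, and $F-X$ for the others.

Put $c=7k$. Relative to the host $H$, define:

- $Y(F)$, the set of vertices with at most $c$ neighbours in $V(F)$;
- $W(F)$, the set of non-isolated vertices of $H-N(Y(F))$;
- $\Delta(F)=\{v\in W(F):d_F(v)<2\}$.

By (4), each host has only polynomially many possible sets $W(F)$.

**Lemma 9.** *Within a fixed host:*

1. *$d_F$ and $2\cdot\mathbf 1_{W(F)}$ differ at no more than $|\Delta(F)|+6kc$ vertices.*
2. *If $F'\subseteq F$ and $X\subseteq Y(F')$, then $W(F')\subseteq W(F)\setminus(X\cup N(X))$.*
3. *If $X\subseteq Y(F-X)$, then $\Delta(F-X)\subseteq\Delta(F)$.*

*Proof.* By (4), the set $V(F)\cap N(Y(F))$ has at most $2kc$ vertices. Every vertex of $V(F)\setminus W(F)$ belongs to this set or is joined to it by an edge of $F$. Hence $|V(F)\setminus W(F)|\le6kc$, which gives part 1.

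For part 2, note that $Y(F)\subseteq Y(F')$. Deleting $N(Y(F'))$ removes $N(X)$ and isolates every remaining vertex of $X$.

Part 3 follows from part 2, because $F$ and $F-X$ have the same degrees outside $X\cup N(X)$. ∎

### 5.3 Splitting pieces

Start with $F=E(C)$ and the host $(V,V,[k])$, and split recursively. The *generation* of a piece is the number of host changes on its path from the root. Every host change will lower the rank, so generations are less than $2k$.

Define constants

$$\kappa_0=4c,\qquad\tau_j=\kappa_j+6kc,\qquad\kappa_{j+1}=\tau_j+4c.$$

We maintain the invariant

$$|\Delta(F)|\le\kappa_j\quad\text{for every piece of generation }j.\tag{5}$$

It holds at the root, where $\Delta(F)=\emptyset$. By Lemma 9(1), it implies that $d_F$ has at most $\tau_j$ terminals.

Consider a piece of generation $j$, and write $U=V(F)$ and $d=d_F$. Apply any available split below, discarding empty children.

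**Split 1.** Given a partition $I=I_1\cup I_2$ into nonempty parts, a *mixed path* is a pair of arcs, one with label in each part, joining a vertex $v$ with $d(v)=2$ to two distinct vertices. The split is available if, for some such partition and some $Z\subseteq U$ with $|Z|\le c$, the graph $H[U\setminus Z]$ has no mixed path.

Make each of the at most $2c$ edges of $F_Z$ a separate leaf. Represent each remaining edge by an arc of $H$, and let $F^h$ consist of those with label in $I_h$, for $h=1,2$. Let $V_h$ be the set of endpoints of all arcs of $H[U\setminus Z]$ with label in $I_h$. The child $F^h$ receives the host $(A\cap V_h,B\cap V_h,I_h)$, which has lower rank.

Suppose $v\in V_h$ is neither a terminal of $d$ nor in $V(F_Z)$. Its two $F$-edges lie in the same child, since there is no mixed path. That child is $F^h$, since otherwise an $I_h$-arc at $v$ would form a mixed path with one of them. Thus at most $\tau_j+4c$ vertices of the new host have degree less than $2$ in $F^h$, and (5) holds.

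**Split 2.** The split is available if $A=B$ and there is a nonempty set $T\subseteq U$, independent in $H$, with $d(N(T))-d(T)\le c$.

Put $S=N(T)\cap U$. Enlarge $T$ to the set of all isolated vertices of $H[U\setminus S]$. This preserves $S$ and the inequality. The children are $F-T$, with host $H$, and $F_T$, with the lower-rank host $(S,T,[k])$.

The total degree of $S$ in $F-T$ is $d(S)-d(T)\le c$. Hence $T\subseteq Y(F-T)$, and Lemma 9(3) gives (5) for $F-T$. At most $\tau_j+c$ vertices of $S\cup T$ have degree less than $2$ in $F_T$, which gives (5) for $F_T$.

**Split 3.** The split is available if $A\cap B=\emptyset$ and there is a nonempty $T\subseteq B\cap U$ such that

$$R=(A\cap U)\setminus N(T)\ne\emptyset\qquad\text{and}\qquad d(N(T))-d(T)\le c.$$

The sets $T,R$ lie on opposite sides of $H$ and have no edges between them. Also, $F$ is the disjoint union of $F_T$, $F_R$ and a set $F^0$ of $d(N(T))-d(T)\le c$ edges. We use only these properties, which are symmetric in $T$ and $R$. They give $R\subseteq Y(F_T)$ and $T\subseteq Y(F_R)$.

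We claim that $W(F_T)$ and $W(F_R)$ are disjoint. Let $v\in A\cap W(F_T)$. By Lemma 9(2), $v\notin Y(F_T)$, so $v$ has a neighbour in $V(F_T)\cap B=T$. Lemma 9(2) then gives $v\notin W(F_R)$. The argument for $v\in B\cap W(F_R)$ is symmetric.

By symmetry, we may therefore assume that $|\Delta(F)\cap W(F_T)|\le\kappa_j/2$. The children are $F_T$ and $F-T=F_R\cup F^0$, both with host $H$.

Every neighbour of $T$ in $V(F-T)$ is an endpoint of $F^0$ on the side opposite to $T$. There are at most $c$ such vertices, so Lemma 9(3) gives (5) for $F-T$. By Lemma 9(2), $W(F_T)$ avoids $R\cup N(R)\supseteq V(F_R)$. Hence

$$\Delta(F_T)\subseteq\bigl(\Delta(F)\cap W(F_T)\bigr)\cup V(F^0).$$

This set has at most $\kappa_j/2+2c\le\kappa_j$ vertices, which gives (5) for $F_T$.

Every child has lower rank, or has the same host and fewer edges, or is declared a leaf. So the recursion terminates.

### 5.4 Unsplittable pieces are simple

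The degree function of a single edge is simple. The next lemma handles the remaining leaves.

**Lemma 10.** *If no split is available, then $d$ is simple.*

*Proof.* We first construct $\Sigma$. Let $Z$ always denote the set of endpoints of the arcs chosen so far. It will have at most $5k\le c$ vertices.

Process the labels $i\in I$ in turn. The graph $H[U\setminus Z]$ has an arc with label $i$. If $|I|=1$, this holds because $Z=\emptyset$ and $F\ne\emptyset$. If $|I|>1$, it holds because Split 1 would otherwise be available with $I_1=\{i\}$. Among these arcs, choose a tail $u$ minimizing $f_i$ and a head $v$ maximizing $f_i$. Add the arc $e_i=(u,v,i)$ to $\Sigma$. Its interval contains the interval of every arc with label $i$ that remains in $H[U\setminus Z]$.

While $\Sigma$ is not linked, let $I_1$ be the set of labels whose arcs $e_i$ lie in one of its components, and let $I_2=I\setminus I_1$. Since Split 1 is unavailable, $H[U\setminus Z]$ has a mixed path. Add its two arcs to $\Sigma$. Each touches the $e_i$ with its label, so the number of components falls.

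In the end $\Sigma$ is linked, has at most $3k$ arcs, and has degrees at most $d$. Every arc of $H[U]$ touches $\Sigma$: it either meets $Z$ or touches the $e_i$ with its label. It remains to realize $d'=d-\deg_\Sigma$ as the degree function of a multiset of edges of $H[U]$.

*Case $A\cap B=\emptyset$.* We have $d'(A)=d'(B)$. By Hall's theorem, it suffices to show that $d'(N(T))\ge d'(T)$ for every nonempty $T\subseteq B\cap U$. This is clear if $N(T)\supseteq A\cap U$. Otherwise, since Split 3 is unavailable,

$$d'(N(T))\ge d(N(T))-3k>d(T)\ge d'(T).$$

*Case $A=B$.* We use Tutte's perfect $b$-matching theorem [11, Chapter 31]. It states that $d'$ is realizable if and only if every $S\subseteq U$ satisfies

$$d'(S)\ge d'(T)+q.\tag{6}$$

Here $T$ is the set of isolated vertices of $H[U\setminus S]$, and $q$ is the number of its other components with odd total $d'$.

Two arcs $(u,v,i)$ and $(u',v',i)$ of $H[U\setminus S]$ lie in the same component: if $f_i(u)\le f_i(u')$, then $(u,v',i)$ is also an arc. Distinct components therefore use disjoint sets of labels, and $q\le k$.

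If $T\ne\emptyset$, then $d(S)-d(T)>7k$, since Split 2 is unavailable. Thus $d'(S)-d'(T)>k$, and (6) holds.

Suppose $T=\emptyset$ and (6) fails. Since $d'(U)$ is even, $q\equiv d'(S)\pmod2$, and so $q\ge2$. Also,

$$|S|\le d(S)\le d'(S)+6k<q+6k\le c.$$

Take $Z=S$, and let $I_1$ be the set of labels used in one component. Then Split 1 is available, a contradiction. ∎

### 5.5 Enumerating the demands

We construct families $\mathcal H_j$ of hosts and $\mathcal D_j$ of demands for $0\le j<2k$, without knowing $C$. Begin with $\mathcal H_0=\{(V,V,[k])\}$.

For every $H\in\mathcal H_j$ and every set $X$ of at most $2k$ vertices, let $W$ be the set of non-isolated vertices of $H-N(X)$. Put into $\mathcal D_j$ all demands that differ from $2\cdot\mathbf 1_W$ at no more than $\tau_j$ vertices.

A new host in Split 1 is determined by $H,U,Z,I_h$. A new host in Split 2 is determined by $H,U,N(T)$. Let $\mathcal H_{j+1}$ consist of all hosts defined in these ways, where $H\in\mathcal H_j$ and $U\subseteq V(H)$ is the support of a member of $\mathcal D_j$. There are polynomially many choices, by (4) and the bound $|Z|\le c$.

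Let $\mathcal D$ be the union of the $\mathcal D_j$, together with the degree functions of single edges. It is computable in polynomial time, and its members have $O(1)$ terminals. By induction on $j$, using (4), (5) and Lemma 9(1), every piece of generation $j$ has its host in $\mathcal H_j$ and its degree function in $\mathcal D_j$.

After suppressing nodes with one child, the recursion tree is therefore a decomposition within $\mathcal D$. Its leaves partition the edges of the connected graph $C$, so its overlap graph is connected. This proves Proposition 8 and Theorem 2. ∎

## 6. The dichotomy and its consequences

*Proof of Theorem 3.* If the unit ball is a polytope, its facets have algebraic coefficients. Theorem 2 solves MSTSP, and [2] solves MaxTSP by reducing it to polynomially many transportation problems. Otherwise, by Theorem 1, it suffices to show that the norm is curved.

Klee [9] proved that a convex body is a polytope if all its two-dimensional projections are polygons. Apply this to the polar of the unit ball. It follows that some plane through the origin meets the unit ball in a set that is not a polygon. Choose a basis $u,w$ of that plane.

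The function $\varphi(t)=\|u+tw\|$ is convex and semialgebraic, so it is analytic outside a finite set. If $\varphi''$ vanished outside that set, then $\varphi$ would have finitely many linear pieces and the section would be a polygon. Hence $\varphi$ is analytic near some $t_0$ with $\varphi''(t_0)>0$.

Replace $u$ by the unit vector in direction $u+t_0w$. Now

$$\varphi(t)=1+\alpha t+\beta t^2/2+O(|t|^3),\qquad\beta>0.$$

For small $t$, homogeneity gives

$$\|u+t(w-\alpha u)\|=(1-\alpha t)\,\varphi\!\left(\frac t{1-\alpha t}\right)=1+\beta t^2/2+O(|t|^3).$$

Thus (1) holds with $a=u$, $b=(w-\alpha u)/\sqrt\beta$ and a large enough $K$. Condition (1) is a first-order condition on $a,b,K$ with rational coefficients. By the Tarski–Seidenberg transfer principle, it also has a real algebraic solution. ∎

**Corollary 11.** *The following hold in the Euclidean plane and under every fixed curved norm.*

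1. *Neither MaxTSP nor MSTSP has a fully polynomial-time approximation scheme, unless $\mathrm P=\mathrm{NP}$.*
2. *Under the Exponential Time Hypothesis (ETH), there is $\eta>0$ such that neither problem has a $(1-\varepsilon)$-approximation scheme with running time $2^{O(\varepsilon^{-\eta})}n^{O(1)}$.*
3. *Under ETH, MaxTSP has no exact algorithm with running time $2^{o(\sqrt n)}$.*

*Proof.* By Theorem 1, a 3-SAT instance of size $s$ reduces in polynomial time to an instance with relative gap at least $s^{-h}$, for a constant $h$. This gives part 1, and it gives part 2 for sufficiently small $\eta$.

Under ETH, Hamiltonian Cycle in $n$-vertex grid graphs has no $2^{o(\sqrt n)}$-time algorithm [3]. The reduction of Section 3 uses one point per vertex, which gives part 3. ∎

Part 2 shows that the $2^{\mathrm{poly}(1/\varepsilon)}$ dependence in the scheme of Kozma and Mömke [10] is necessary under ETH, up to the exponent of $1/\varepsilon$, already in the plane.
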